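\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[An invariance principle for elliptic operators]
{Sub-Gaussian inequalities and an invariance principle via area functions for elliptic operators with applications}
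\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-\dv A\nabla$ be an elliptic operator with real, bounded, measurable and possibly non-symmetric coefficients in a uniform domain satisfying the capacity density condition. We prove that the area function of a solution controls its non-tangential oscillation with Gaussian decay in elliptic measure. This extends the Chang--Wilson--Wolff theorem and the sharp good-$\lambda$ inequality of Ba\~nuelos and Moore to all such operators, including those with singular elliptic measure. We then show that, under Kolmogorov's condition, a solution restricted to the cone at a random boundary point is approximated almost surely by a Brownian motion whose clock is a weighted area integral. As applications we obtain the laws of the iterated logarithm of Kolmogorov and Chung with their exact constants.
\end{abstract}
\maketitle

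\section{Introduction and main results}

For a harmonic function $u$ in $\R^n\times(0,\infty)$, the quantities
\[
Nu(x)=\sup_{|x-y|<t}|u(y,t)|,\qquad
Su(x)=\Big(\int_{|x-y|<t}|\nabla u(y,t)|^2t^{1-n}\,dy\,dt\Big)^{1/2}
\]
behave like the maximal function and the square function of a martingale. If $u$ vanishes at infinity, their $L^p$ norms are comparable for $0<p<\infty$ \cite{BG,FS}. Chang, Wilson and Wolff \cite{CWW} proved that the boundary values of $u$ are locally exponentially square integrable when $Su$ is bounded. After work of Murai and Uchiyama \cite{MU}, Ba\~nuelos and Moore \cite{BM1} obtained the sharp inequality
\begin{equation}\label{classical}
|\{Nu>2\lambda,\ Su\le\varepsilon\lambda\}|\le Ce^{-c/\varepsilon^2}|\{Nu>\lambda\}|,
\end{equation}
with a wider cone in $Su$, for harmonic functions in Lipschitz domains.

Let $S(x,t)$ be the area function of the part of the cone between heights $t$ and $1$. Ba\~nuelos, Kleme\v s and Moore \cite{BKM1,BKM2} proved the law of the iterated logarithm
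\begin{equation}\label{BKM}
c\le\limsup_{t\to0}\frac{|u(x,t)|}{\sqrt{S(x,t)^2\log\log S(x,t)}}\le C
\end{equation}
at almost every $x$ where $S(x,t)\to\infty$ and Kolmogorov's condition, recalled in \eqref{Kol} below, holds. One half of Chung's law, the lower bound for the limit inferior, is also known. The monograph \cite{BM2} gives an account of these results. For harmonic Bloch functions see Makarov \cite{Ma} and Llorente \cite{Ll}.

For divergence form operators with measurable coefficients, $L^p$ comparisons with respect to elliptic measure are due to Dahlberg, Jerison and Kenig \cite{DJK}. Akman, Hofmann, Martell and Toro \cite{AHMT1} extended the bound of $S$ by $N$ to the domains considered here. Sweezy \cite{Sw} proved the Chang--Wilson--Wolff theorem for a restricted class of operators in the half-space. To our knowledge, two questions have remained open. Do \eqref{classical} and \eqref{BKM} hold for every real elliptic operator? Is there a normalization in which the laws of Kolmogorov and Chung hold with exact constants, as they do for martingales? We answer both affirmatively.

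Let $\Omega\subset\R^{n+1}$ be a uniform domain satisfying the capacity density condition; if $n=1$ we take $\Omega$ to be a Lipschitz domain. Let $L=-\dv A\nabla$, where $A$ is real, bounded, measurable and uniformly elliptic. A \emph{solution} is a real $u\in W^{1,2}_{\rm loc}(\Omega)$ with $Lu=0$. Write $\delta(X)=\dist(X,\pO)$ and $\Delta(\xi,r)=B(\xi,r)\cap\pO$. Fix a pole $X_0\in\Omega$. Let $\omega=\omega^{X_0}$ be the elliptic measure and $G=G_L(X_0,\cdot)$ the Green function, and put
\[
r_0=c_*\min\{\delta(X_0),\diam\pO\},
\]
where $c_*$ is a small geometric constant fixed in Section \ref{s:pde}. For $\xi\in\pO$ define
\begin{gather*}
\Gamma_\alpha(\xi;t,r)=\{X\in\Omega:\ |X-\xi|<(1+\alpha)\delta(X),\ t<\delta(X)\le r\},\\
N_\alpha u(\xi;t,r)=\sup_{\Gamma_\alpha(\xi;t,r)}|u|,\qquad
S_\alpha u(\xi;t,r)=\Big(\int_{\Gamma_\alpha(\xi;t,r)}|\nabla u|^2\delta^{1-n}\,dX\Big)^{1/2}.
\end{gather*}
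We abbreviate $(\xi;0,\infty)$ to $(\xi)$, and $(\xi;t,r_0)$ to $(\xi;t)$.

Our first result is a local sub-Gaussian estimate.

\begin{theorem}\label{T1}
For every $\alpha>0$ there is $\beta>1$, depending only on $\alpha$, $n$ and the uniformity constants of $\Omega$, with the following property. Let $u$ be a solution, let $\Delta$ be a surface ball of radius $r\le r_0$, and let $\lambda,K>0$. Then the set of $\xi\in\Delta$ such that
\[
\osc_{\Gamma_\alpha(\xi;t,r)}u>K\lambda\quad\text{and}\quad S_\beta u(\xi;t/\beta,\beta r)\le\lambda
\qquad\text{for some }t\in[0,r)
\]
has $\omega$-measure at most $Ce^{-cK^2}\omega(\Delta)$. The constants $C,c>0$ depend only on $\alpha$, $n$, the constants of $\Omega$ and the ellipticity of $A$.
\end{theorem}

Exponential square integrability, the analogue of \eqref{classical} and the upper bound in \eqref{BKM} follow; see Corollary \ref{C1}.

The proof in \cite{CWW} starts from a Calder\'on reproducing formula with a compactly supported kernel, which comes from translation invariance. For general $L$ there is no such structure, and $\omega$ may be singular with respect to surface measure even in the half-plane \cite{CFK}. The kernels furnished directly by the Green function have tails, and an area function does not control those tails pointwise. We instead freeze a function near the boundary at each dyadic scale and apply the Riesz formula to the difference of two consecutive approximations. This gives an exact It\^o formula along cones (Proposition \ref{Ito}), whose martingale part is a sum of compactly supported H\"older atoms of $\omega$-mean zero. In the half-space, related identities for the Laplacian appear in \cite{BKM1,GKLN,LN}.

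Applied to $u^2$, the same formula identifies the variance of $u$. Let $\Psi\ge0$ be a compactly supported Lipschitz function on $[1,\infty)$ with $\Psi(1)>0$, and set
\begin{equation}\label{clock}
\begin{gathered}
\kappa_\Psi(X,\xi)=\frac{\Psi(|X-\xi|/\delta(X))}{\int_{\pO}\Psi(|X-\eta|/\delta(X))\,d\omega(\eta)},\\
V(\xi,t)=2\int_{\{t<\delta\le r_0\}}\kappa_\Psi(X,\xi)\,G(X)\,A\nabla u\cdot\nabla u\,dX.
\end{gathered}
\end{equation}
Near the boundary $G\kappa_\Psi\approx\Psi(|X-\xi|/\delta)\,\delta^{1-n}$, so $V$ is a weighted area integral. Fix any $\alpha>0$. Let $\K$ be the set of $\xi\in\pO$ at which, as $t\to0$, we have $S_\alpha u(\xi;t)\to\infty$ and
\begin{equation}\label{Kol}
S_\alpha u(\xi;t/2)^2-S_\alpha u(\xi;t)^2=o\Big(\frac{S_\alpha u(\xi;t)^2}{\log\log S_\alpha u(\xi;t)}\Big).
\end{equation}
If $u$ has uniformly bounded oscillation on the balls $B(X,\delta(X)/2)$, the left side of \eqref{Kol} is bounded, and $\K$ is the whole set where the truncated area function diverges.

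\begin{theorem}\label{T2}
Let $u$ be a solution. There is a probability space carrying a random point $\xi$ with law $\omega/\omega(\pO)$, a standard Brownian motion $W$, and a continuous non-increasing random function $T:(0,\infty)\to[0,\infty)$, such that the following hold almost surely on $\{\xi\in\K\}$.
\begin{enumerate}
\item As $t\to0$, we have $V(\xi,t)\approx S_\alpha u(\xi;t)^2$ and $T(t)/V(\xi,t)\to1$.
\item For every $\beta>0$, as $X\to\xi$ in $\Gamma_\beta(\xi)$,
\[
u(X)=W\big(T(\delta(X))\big)+o\bigg(\sqrt{\frac{V(\xi,\delta(X))}{\log\log V(\xi,\delta(X))}}\bigg).
\]
\end{enumerate}
\end{theorem}

The error in (2) is below the scale of Chung's law. We can therefore transfer both laws from Brownian motion.

\begin{theorem}\label{T3}
Let $u$ be a solution and let $\beta\ge1/c_0$, where $c_0$ is the corkscrew constant of $\Omega$. For $\omega$-almost every $\xi\in\K$,
\begin{gather}
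\limsup_{X\to\xi,\ X\in\Gamma_\beta(\xi)}\frac{u(X)}{\sqrt{2V(\xi,\delta(X))\log\log V(\xi,\delta(X))}}=1,\label{LIL}\\
\liminf_{t\to0}\sqrt{\frac{\log\log V(\xi,t)}{V(\xi,t)}}\;N_\beta u(\xi;t)=\frac{\pi}{\sqrt8}.\label{Chung}
\end{gather}
If $\Omega$ is a Lipschitz domain and $A$ is the identity, then every $\beta>0$ is allowed, the conclusions hold almost everywhere on $\K$ for surface measure, and $V(\xi,t)$ may be replaced by
\[
\frac{2}{m_\alpha}S_\alpha u(\xi;t)^2,\qquad m_\alpha=|\{z\in\R^n:\ |z|^2<\alpha^2+2\alpha\}|.
\]
\end{theorem}

Thus \eqref{BKM} holds with $c=C=2|\{z\in\R^n:|z|<1\}|^{-1/2}$.

Section \ref{S2} collects the geometric, elliptic and probabilistic background. In Section \ref{S3} we establish the It\^o formula and Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{S4} and \ref{S5}. The last section shows that in the half-space Theorem \ref{T1} holds for any two apertures $\alpha<\beta$.

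We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for a two-sided bound. Constants may depend on $n$, the constants of $\Omega$, the ellipticity of $A$, the apertures and $\Psi$. A constant is \emph{geometric} if it depends only on $n$ and the uniformity constants of $\Omega$. We put
\[
\ell(s)=\log\log(s+e^e),\qquad h(s)=s/\ell(s).
\]
The function $h$ is increasing, and $h(Cs)\le Ch(s)$ for $C\ge1$.

\section{Preliminaries}\label{S2}

\subsection{Uniform domains}
A domain $\Omega$ is uniform if it has the following two properties.
\begin{itemize}
\item For $\xi\in\pO$ and $0<r<\diam\pO$ there is a corkscrew point $X_{\xi,r}$, with $B(X_{\xi,r},c_0r)\subset\Omega\cap B(\xi,r)$.
\item Any $X,Y\in\Omega$ are joined by a chain of at most $C\log\big(2+\frac{|X-Y|}{\min\{\delta(X),\delta(Y)\}}\big)$ balls in $\Omega$, each with diameter comparable to its distance from $\pO$.
\end{itemize}
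Note that $X_{\xi,r}\in\Gamma_\beta(\xi)$ for $\beta\ge1/c_0$. The capacity density condition says that the capacity of $\overline{B(\xi,r)}\setminus\Omega$ relative to $B(\xi,2r)$ is at least $cr^{n-1}$ for all such $\xi$ and $r$. Lipschitz and NTA domains have all these properties.

For $R\ge2$ and $k\in\mathbb Z$ put
\begin{gather*}
U_k^R(\xi)=\{X\in\Omega:\ |X-\xi|<R2^{-k},\ \delta(X)>2^{-k}/R\},\\
e_k^R(v;\xi)=\Big(2^{k(n-1)}\int_{U_k^R(\xi)}|\nabla v|^2\,dX\Big)^{1/2}.
\end{gather*}
Poincar\'e's inequality along chains, together with Moser's local bound, gives $R'\ge R$, depending only on $R$ and geometric constants, such that
\begin{equation}\label{Poinc}
\inf_{c\in\R}\ 2^{k(n+1)}\int_{U_k^R(\xi)}|v-c|^2\,dX\le C_R\,e_k^{R'}(v;\xi)^2,\qquad
\osc_{U_k^R(\xi)}u\le C_R\,e_k^{R'}(u;\xi)
\end{equation}
for all $v\in W^{1,2}_{\rm loc}(\Omega)$ and all solutions $u$.

\subsection{Systems of dyadic cubes}
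We use the adjacent systems of Hyt\"onen and Kairema \cite[Section 4]{HK}, with generations repeated and renumbered. There are a dimensional constant $C_n\ge1$ and at most $C_n$ systems $(\D_k^\nu)_{k\in\mathbb Z}$ of Borel partitions of $\pO$ such that:
\begin{itemize}
\item $\D_{k+1}^\nu$ refines $\D_k^\nu$;
\item each $Q\in\D_k^\nu$ satisfies $\Delta(z_Q,2^{-k}/C_n)\subset Q\subset\Delta(z_Q,C_n2^{-k})$ for some $z_Q\in Q$;
\item each surface ball of radius $2^{-k}$ lies in a cube of $\D_k^\nu$ for some $\nu$.
\end{itemize}

\subsection{Elliptic measure and the Green function}\label{s:pde}
Put $r_1=10^3C_nr_0$. If the geometric constant $c_*$ is small enough, then for every $\xi\in\pO$ we have $\nabla G\in L^2(\Omega\cap B(\xi,r_1))$ and
\begin{align}
&0<\omega(\Delta(\xi,2r))\lesssim\omega(\Delta(\xi,r)), &&0<r\le r_1,\label{doub}\\
&G(X)\approx\delta(X)^{1-n}\,\omega\big(B(X,2\delta(X))\cap\pO\big), &&\delta(X)\le r_1,\label{CFMS}\\
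&\int_{\pO}g\,d\omega=-\int_\Omega A\nabla g\cdot\nabla G\,dX, &&g\in C_0^\infty(B(\xi,r_1)).\label{Riesz}
\end{align}
See \cite[Section 2]{AHMT1} and \cite[Section 2]{AHMT2}, and \cite{Ke,KKPT} for planar Lipschitz domains. The Riesz formula \eqref{Riesz} is often stated for almost every pole, but both sides are continuous in the pole off the support of $g$. By mollification, it holds when $g$ has compact support in $B(\xi,r_1)$ and is the sum of a Lipschitz function and a $W^{1,2}$ function compactly supported in $\Omega$. Away from $X_0$, the function $G$ is a positive solution of the adjoint equation, so it satisfies the Harnack and Caccioppoli inequalities.

Suppose that $r_0\ge1$ and $k\ge0$. By \eqref{doub}, a cube of $\D_k^\nu$ and each of its children have comparable measure. Hence, if $x\ge0$ is constant on the cubes of $\D_{k+p}^\nu$, then
\begin{equation}\label{reg}
\max_Qx\le\frac{C_p}{\omega(Q)}\int_Qx\,d\omega,\qquad Q\in\D_k^\nu.
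\end{equation}
Local doubling also implies that cubes have thin boundaries \cite[Section 2.3]{AHMT1}: there is $\gamma\in(0,1/2]$ such that
\begin{equation}\label{thin}
\omega\{\xi\in Q:\ \dist(\xi,\pO\setminus Q)\le s2^{-k}\}\lesssim s^{2\gamma}\omega(Q),\qquad Q\in\D_k^\nu,\ s>0.
\end{equation}

\subsection{Two martingale lemmas}
A \emph{family of atoms of width} $b\ge1$ consists of functions $a_{k,j}$ on $\pO$, $k\ge0$, and centres $z_{k,j}\in\pO$ which are $2^{-k}$-separated for each $k$. We require that $a_{k,j}$ vanishes off $\Delta(z_{k,j},b2^{-k})$, that $\int a_{k,j}\,d\omega=0$, and that $\|a_{k,j}\|_k<\infty$, where
\[
\|a\|_k=\sup|a|+\sup_{\xi\ne\eta}\frac{|a(\xi)-a(\eta)|}{(2^k|\xi-\eta|)^{1/2}}.
\]
We write
\[
a_k=\sum_ja_{k,j},\qquad a_k^*(\xi)=\max\{\|a_{k,j}\|_k:\ |\xi-z_{k,j}|\le4C_nb2^{-k}\}.
\]
An empty maximum is $0$. The first lemma is the dyadic part of the argument of \cite{CWW}; see \cite{LPW} for related inequalities.

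\begin{lemma}\label{atoms}
Let $f_m=\sum_{k<m}a_k$ and $\Sigma_m=\sum_{k<m}(a_k^*)^2$. For $\xi_0\in\pO$ and $\lambda,K>0$,
\[
\omega\{\xi\in\Delta(\xi_0,1):\ |f_m|>K\lambda\text{ and }\Sigma_m\le\lambda^2\text{ for some }m\}
\le Ce^{-cK^2}\omega(\Delta(\xi_0,5C_nb)),
\]
where $C,c$ depend only on $n$ and $b$. Moreover, almost everywhere,
\begin{equation}\label{upper}
|f_m|\le C\sqrt{\Sigma_m\,\ell(\Sigma_m)}+O(1)\qquad\text{as }m\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Take $p$ with $b\le2^p<2b$. Each ball $\Delta(z_{k,j},b2^{-k})$ lies in a cube $I_{k,j}\in\D_{k-p}^\nu$. After splitting the family, we may assume that $\nu$ is fixed. Let $\G_k$ be generated by $\D^\nu_{k-p}$. Then $\E[a_l|\G_k]=0$ for $l\ge k$, so $M_k=\E[f_k|\G_k]$ is a martingale with $M_0=0$.

On $I\in\D^\nu_{k-p}$ let $c_k=\max\{\|a_{k,j}\|_k:I_{k,j}=I\}$. Boundedly many $j$ occur here, and $c_k\le a_k^*$. We have $|a_k|\lesssim c_k$, and $|a_l-\E[a_l|\G_k]|\lesssim2^{(l-k)/2}c_l$ for $l<k$. Therefore
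\[
|M_{k+1}-f_{k+1}|+|M_{k+1}-M_k|\le b_k:=C\sum_{l\le k}2^{(l-k)/2}c_l,\qquad\sum_{k<m}b_k^2\lesssim\Sigma_m.
\]
Since $b_k$ is $\G_k$-measurable, Hoeffding's lemma shows that $\exp(sM_m-\frac{s^2}2\sum_{k<m}b_k^2)$ is a supermartingale for each real $s$. Apply the maximal inequality with $s=\pm cK/\lambda$ on each cube of $\D^\nu_{-p}$ which meets $\Delta(\xi_0,1)$. This proves the first assertion for large $K$, and for bounded $K$ it is trivial. The second follows from the Borel--Cantelli lemma with $\lambda^2=2^q$ and $K=C\sqrt{\log q}$, $q=2,3,\dots$
\end{proof}

The second lemma is a variant of L\'evy's conditional Borel--Cantelli lemma; compare \cite{Fr}.

\begin{lemma}\label{ratio}
Let $(\G_k)$ be a filtration, let $x_k\ge0$ be $\G_{k+1}$-measurable, and let $\bar x_k=\E[x_k|\G_k]<\infty$. Assume that $\E[\exp(cx_k/\bar x_k)|\G_k]\le2$ on $\{\bar x_k>0\}$ for some $c>0$; this holds if $x_k\le C\bar x_k$. Then almost surely, for every non-decreasing sequence $\tau_k\to\infty$ with $\bar x_k=o(h(\tau_k))$,
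\[
\sum_{k\le m}(x_k-\bar x_k)=o\Big(\tau_m+\sum_{k\le m}\bar x_k\Big).
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $\E[e^{s(x_k-\bar x_k)}|\G_k]\le e^{Cs^2\bar x_k^2}$ when $|s|\bar x_k\le c/2$. Fix $\theta\in(0,1)$, and let $\varepsilon$ be a small multiple of $\theta^2$. For an integer $q\ge2$ put
\[
s=\frac{3\log q}{\theta2^q},\qquad y_k=(x_k-\bar x_k)\mathbf 1_{\{\bar x_k\le\varepsilon2^q/\log q\}}.
\]
The two processes $\exp\big(\pm s\sum_{k\le m}y_k-\frac{s\theta}3\sum_{k\le m}\bar x_k\big)$ are supermartingales. So with probability at least $1-2q^{-2}$, we have $|\sum_{k\le m}y_k|\le\theta2^q$ for all $m$ with $\sum_{k\le m}\bar x_k\le2^q$. Almost surely this holds for all large $q$.

Given a large $m$, choose $q$ with $2^{q-1}<\tau_m+\sum_{k\le m}\bar x_k\le2^q$. Since $\max_{k\le m}\bar x_k=o(h(2^q))$, we have $y_k=x_k-\bar x_k$ for all $k\le m$. Finally let $\theta\to0$ along a sequence.
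\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

\subsection{An It\^o formula along cones}
In this subsection $r_0\ge1$. For $k\ge-3$, let $\{\xi_{k,j}\}_j$ be a maximal $2^{-k}$-separated subset of $\pO$. Define on $\R^{n+1}$
\[
\phi_{k,j}(X)=(3-2^k|X-\xi_{k,j}|)_+,\qquad
\theta_{k,j}=\frac{\phi_{k,j}}{\max\{1,\sum_i\phi_{k,i}\}}.
\]
Then $|\nabla\theta_{k,j}|\lesssim2^k$, and $\sum_j\theta_{k,j}=1$ where $\delta\le2^{-k}$.

From now on $k\ge0$. Let $X_{k,j}$ be a corkscrew point for $\xi_{k,j}$ and the radius $2^{-k}$. For $v\in W^{1,2}_{\rm loc}(\Omega)$, let $\bar v_{k,j}$ be the mean of $v$ on $B(X_{k,j},c_02^{-k-1})$, and put
\[
v_k=\sum_j\bar v_{k,j}\,\theta_{k,j}+\Big(1-\sum_j\theta_{k,j}\Big)v.
\]
The second term vanishes where $\delta\le2^{-k}$, so $v_k$ is defined on $\pO$. Also $v_k=v$ where $\delta\ge3\cdot2^{-k}$.

Fix a smooth non-increasing $\chi$ with $\chi=1$ on $[0,4]$ and $\chi=0$ on $[8,\infty)$. Put $\chi_k=\chi(2^k\delta)$ and $\zeta_k=\chi_k-\chi_{k+1}$. Then $\zeta_k$ is supported where $2\le2^k\delta\le8$. Fix also a smooth $\Psi_0\ge0$ with $\Psi_0=1$ on $[0,2]$ and $\Psi_0=0$ on $[3,\infty)$, and let $\kappa=\kappa_{\Psi_0}$ as in \eqref{clock}. At each point where $\delta$ is differentiable,
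\begin{equation}\label{mean}
\int\kappa(X,\xi)\,d\omega(\xi)=1,\qquad\int\nabla_X\kappa(X,\xi)\,d\omega(\xi)=0.
\end{equation}

Put $z_{k,j}=\xi_{k-3,j}$ and $g_{k,j}=\theta_{k-3,j}\,(v_{k+1}-v_k)$. For $\xi\in\pO$ define
\begin{align*}
\Lambda_kv(\xi)&=v_k(\xi)+\int_\Omega\kappa(X,\xi)\,A\nabla v_k\cdot\nabla(\chi_kG)\,dX,\\
a_{k,j}[v](\xi)&=g_{k,j}(\xi)+\int_\Omega\kappa(X,\xi)\,A\nabla g_{k,j}\cdot\nabla G\,dX\\
&\qquad+\int_\Omega\theta_{k-3,j}\,\zeta_k\,G\,A\nabla v\cdot\nabla_X\kappa(X,\xi)\,dX.
\end{align*}
Finally let $R_0=300C_n+8/c_0$, let $R_1=R_0'$ be as in \eqref{Poinc}, and write $U_k=U_k^{R_1}$ and $e_k=e_k^{R_1}$. The constant $R_1$ is geometric.

\begin{prop}\label{Ito}
Let $v\in W^{1,2}_{\rm loc}(\Omega)$ satisfy $\dv A\nabla v=F\in L^1_{\rm loc}(\Omega)$.
\begin{enumerate}
\item The $a_{k,j}[v]$ form a family of atoms of width $50$ with centres $z_{k,j}$, and $a_k^*[v](\xi)\lesssim e_k(v;\xi)$.
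\item The number $v_k(\xi)$ is a mean of $v$ with respect to a probability measure on $U_k(\xi)$, and $|\Lambda_kv(\xi)-v_k(\xi)|\lesssim e_k(v;\xi)$.
\item For every $\xi\in\pO$,
\begin{equation}\label{ito}
\Lambda_{k+1}v(\xi)-\Lambda_kv(\xi)=\sum_ja_{k,j}[v](\xi)+\int_\Omega\kappa(X,\xi)\,\zeta_k\,G\,F\,dX.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Kernel bounds.} Let $\mathbf K(X,\xi)$ be any one of $\kappa\nabla G$, $G\nabla_X\kappa$ and $\kappa G/\delta$. For $l\ge-3$ let $\Omega_l=\{X\in\Omega:2^{-l-1}<\delta\le2^{-l}\}$. On $\Omega_l$, the kernel $\mathbf K(\cdot,\xi)$ vanishes outside $B(\xi,3\cdot2^{-l})$. By \eqref{doub} and \eqref{CFMS}, the denominator of $\kappa$ is comparable to $\delta^{n-1}G$. Hence $G\kappa+\delta G|\nabla_X\kappa|\lesssim\delta^{1-n}$, and both $G\kappa$ and $\delta G\nabla_X\kappa$ are Lipschitz in $\xi$ with constant $C\delta^{-n}$. The Harnack and Caccioppoli inequalities for $G$ now give
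\begin{gather*}
\|\mathbf K(\cdot,\xi)\|_{L^2(\Omega_l)}\lesssim2^{l(n-1)/2},\\
\|\mathbf K(\cdot,\xi)-\mathbf K(\cdot,\eta)\|_{L^2(\Omega_l)}\lesssim2^{l(n-1)/2}\min\{1,2^l|\xi-\eta|\}.
\end{gather*}
Suppose that a function or vector field $\Phi$ vanishes where $\delta>8\cdot2^{-k}$, and that
\begin{equation}\label{Phi}
|\Phi|\le2^ke\ \text{ where }\delta\le2^{-k-1},\qquad2^{k(n-1)}\int_{\{\delta>2^{-k-1}\}}|\Phi|^2\,dX\le e^2
\end{equation}
for some number $e\ge0$. By the Cauchy--Schwarz inequality, the function $\int_{\Omega_l}\Phi\cdot\mathbf K(X,\cdot)\,dX$ is bounded by $C2^{k-l}e$, and its increment between $\xi$ and $\eta$ is at most $C2^{k-l}e\,(2^l|\xi-\eta|)^{1/2}$. Summing over $l\ge k-3$, we obtain
\begin{equation}\label{holder}
\Big\|\int_\Omega\Phi\cdot\mathbf K(X,\cdot)\,dX\Big\|_k\lesssim e.
\end{equation}

\emph{Size.} Fix $\xi$ and put $B=\Omega\cap B(\xi,250C_n2^{-k})$. Every ball used to define $v_k$ or $v_{k+1}$ on $\overline B$ lies in $U_k^{R_0}(\xi)$, and so does $B\cap\{\delta>2^{-k-1}\}$. This gives the first statement in (2).

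Neither $a_{k,j}[v]$ nor $\Lambda_kv-v_k$ changes when a constant is added to $v$. Subtract the constant given by \eqref{Poinc} with $R=R_0$. Then
\[
|v_k|+|v_{k+1}|+2^{-k}\big(|\nabla v_k|+|\nabla v_{k+1}|\big)
\]
is $\lesssim e_k(v;\xi)$ on $B\cap\{\delta\le2^{-k-1}\}$. On the rest of $B$ its $L^2$ norm is $\lesssim2^{-k(n+1)/2}e_k(v;\xi)$.

If $|\xi-z_{k,j}|\le200C_n2^{-k}$, then $\theta_{k-3,j}$ vanishes on $\Omega\setminus B$. So $\|g_{k,j}\|_k\lesssim e_k(v;\xi)$ on $\pO$, and the fields $A\nabla g_{k,j}$ and $\theta_{k-3,j}\zeta_kA\nabla v$ satisfy \eqref{Phi} with $e=Ce_k(v;\xi)$. By \eqref{holder} we get the bound in (1). The bound in (2) follows from \eqref{holder} applied to $\mathbf 1_B\chi_kA\nabla v_k$ and $\mathbf 1_B\,\delta\,A\nabla v_k\cdot\nabla\chi_k$.

\emph{Support and cancellation.} In the integrals defining $a_{k,j}[v](\xi)$ we have $|X-z_{k,j}|\le24\cdot2^{-k}$ and $|X-\xi|\le3\delta(X)\le24\cdot2^{-k}$. This gives the support condition. By Fubini's theorem, \eqref{mean} and \eqref{Riesz},
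\[
\int a_{k,j}[v]\,d\omega=\int g_{k,j}\,d\omega+\int_\Omega A\nabla g_{k,j}\cdot\nabla G\,dX=0.
\]

\emph{The identity.} Put $g=v_{k+1}-v_k$. We have $\chi_k=1$ near the support of $g$, and $v_{k+1}=v$ near the support of $\zeta_k$. Hence
\[
A\nabla v_{k+1}\cdot\nabla(\chi_{k+1}G)-A\nabla v_k\cdot\nabla(\chi_kG)=A\nabla g\cdot\nabla G-A\nabla v\cdot\nabla(\zeta_kG).
\]
The function $\kappa(\cdot,\xi)\zeta_kG$ is continuous, belongs to $W^{1,2}$, and has compact support in $\Omega$. Using it as a test function gives
\[
-\int_\Omega\kappa\,A\nabla v\cdot\nabla(\zeta_kG)\,dX=\int_\Omega\kappa\,\zeta_kGF\,dX+\int_\Omega\zeta_kG\,A\nabla v\cdot\nabla_X\kappa\,dX.
\]
Since $\sum_j\theta_{k-3,j}=1$ on the supports of $g$ and $\zeta_k$, these two formulas prove \eqref{ito}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Dilate so that $r=1$. It is enough to consider $t>0$. Let $m$ satisfy $2^{-m-1}<t\le2^{-m}$. Put $R=R_1+1+\alpha$ and $\beta=(R')^2$. The regions $U_k^{R'}(\xi)$, $0\le k\le m$, have bounded overlap and lie in $\Gamma_\beta(\xi;t/\beta,\beta)$. So, if $S_\beta u(\xi;t/\beta,\beta)\le\lambda$,
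\[
\sum_{k\le m}a_k^*[u](\xi)^2\lesssim\sum_{k\le m}e_k^{R'}(u;\xi)^2\lesssim\lambda^2.
\]
Every $X\in\Gamma_\alpha(\xi;t,1)$ lies in $U_k^R(\xi)$ for some $0\le k\le m$. For this $k$ we have $|u(X)-\Lambda_ku(\xi)|\lesssim\lambda$, by \eqref{Poinc} and Proposition \ref{Ito}(2). Now \eqref{ito} with $F=0$ gives
\[
\osc_{\Gamma_\alpha(\xi;t,1)}u\le2\max_{k\le m}\Big|\sum_{l<k}a_l[u](\xi)\Big|+C\lambda.
\]
Lemma \ref{atoms} and \eqref{doub} finish the proof. \qed

\begin{corollary}\label{C1}
For each $\alpha>0$ there is $\beta>1$ such that the following hold for every solution $u$.
\begin{enumerate}
\item If $S_\beta u\le1$ on a surface ball $\Delta$ of radius $r\le r_0$, then
\[
\int_\Delta\exp\Big(c\big(\osc_{\Gamma_\alpha(\xi;0,r)}u\big)^2\Big)\,d\omega(\xi)\le C\omega(\Delta).
\]
\item For $\omega$-almost every $\xi$ with $S_\beta u(\xi;0,r_0)=\infty$,
\[
\limsup_{t\to0}\frac{N_\alpha u(\xi;t)}{S_\beta u(\xi;t/\beta)\sqrt{\log\log S_\beta u(\xi;t/\beta)}}\le C.
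\]
\item Suppose that $\pO$ is unbounded and $\alpha\ge1/c_0$. Let $\mu$ be a doubling measure on $\pO$ such that, for some $C,\vartheta>0$,
\[
\frac{\mu(E)}{\mu(\Delta)}\le C\Big(\frac{\omega^X(E)}{\omega^X(\Delta)}\Big)^\vartheta
\]
whenever $E\subset\Delta=\Delta(\xi,r)$ is Borel and $\delta(X)\ge4r$. Then for all $\lambda,\varepsilon>0$,
\[
\mu\{N_\alpha u>2\lambda,\ S_\beta u\le\varepsilon\lambda\}\le Ce^{-c/\varepsilon^2}\mu\{N_\alpha u>\lambda\}.
\]
In particular $\|N_\alpha u\|_{L^p(\mu)}\le C\sqrt p\,\|S_\beta u\|_{L^p(\mu)}$ for $1\le p<\infty$, whenever the left side is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows by integrating Theorem \ref{T1} in $K$. Part (2) follows from the Borel--Cantelli lemma, as \eqref{upper} did.

For (3) we may assume that $\varepsilon$ is small and that the open set $\mathcal O=\{N_\alpha u>\lambda\}$ has finite measure. Then $\mathcal O\ne\pO$. Cover $\mathcal O$ by Whitney balls $\Delta_i=\Delta(\xi_i,\varrho_i)$ with $\sum\mu(\Delta_i)\lesssim\mu(\mathcal O)$, for which there are points $\xi_i^*\in\pO\setminus\mathcal O$ with $|\xi_i^*-\xi_i|=2\varrho_i$.

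Let $\xi\in\Delta_i$ satisfy $S_\beta u(\xi)\le\varepsilon\lambda$, and let $X\in\Gamma_\alpha(\xi)$ satisfy $\delta(X)\ge c_0\varrho_i$. The corkscrew point $X^*=X_{\xi_i^*,\delta(X)}$ lies in $\Gamma_\alpha(\xi_i^*)$, so $|u(X^*)|\le\lambda$. The points $X$ and $X^*$ lie in a common region $U_k^R(\xi)$, with $R$ depending only on $\alpha$ and $c_0$. If $\beta$ is large, \eqref{Poinc} gives $|u(X)|\le\lambda+C\varepsilon\lambda\le3\lambda/2$.

This applies in particular to $X=X_{\xi,\varrho_i}$. Thus $N_\alpha u(\xi)>2\lambda$ forces the oscillation of $u$ on $\Gamma_\alpha(\xi;0,\varrho_i)$ to exceed $\lambda/2$. Apply Theorem \ref{T1} on $\Delta_i$ with a pole far enough from $\pO$, pass to $\mu$, and sum in $i$. The $L^p$ bound follows by integration with $\varepsilon=c/\sqrt p$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

Dilate so that $r_0=1$. For $\beta>0$ put
\[
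s_k^\beta(\xi)=S_\beta u(\xi;2^{-k-1},2^{-k})^2,\qquad\tau_k^\beta=1+\sum_{0\le l<k}s_l^\beta,\qquad\tau_k=\tau_k^\alpha.
\]
The symbols $O$ and $o$ refer to $k\to\infty$ or $m\to\infty$ at a fixed point $\xi$, and their constants may depend on $\xi$. On $\K$ we have $\tau_k\to\infty$ and $s_k^\alpha=o(h(\tau_k))$, and hence $\tau_{k+1}/\tau_k\to1$. The triangle inequality gives
\begin{equation}\label{near}
\tau_k(\eta)\le\tau_k^{\alpha+1}(\xi)\qquad\text{if }|\xi-\eta|\le2^{-k}.
\end{equation}

\subsection{Change of aperture}

\begin{lemma}\label{aperture}
For almost every $\xi\in\K$ and every $\beta>0$, we have $s_k^\beta=o(h(\tau_k))$, and $\tau_k^\beta\approx\tau_k$ for large $k$.
\end{lemma}

\begin{proof}
By Egorov's theorem it is enough to work on a set $E\subset\K$ where $s_k^\alpha/h(\tau_k)\to0$ uniformly. Let $\xi$ be an $\omega$-density point of $E$. By \eqref{doub}, for large $k$ every surface ball of radius $\alpha2^{-k-3}$ centred in $\Delta(\xi,(2+\beta)2^{-k})$ meets $E$. So each $X\in\Gamma_\beta(\xi)\cap\Omega_k$ lies in $\Gamma_{\alpha/4}(\eta)$ for some $\eta\in E$, and then $B(X,c2^{-k})\subset\Gamma_\alpha(\eta)$. Consequently $\Gamma_\beta(\xi)\cap\Omega_k$ is covered by boundedly many cones $\Gamma_\alpha(\eta)$ with $\eta\in E$ and $|\eta-\xi|\le2^{p-k}$, where $p=p(\alpha,\beta)$. For these $\eta$ and large $k$, uniformity and \eqref{near} give $\tau_k(\eta)\le2\tau_{k-p}(\eta)\le2\tau_k^{\alpha+1}(\xi)$. Hence
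\begin{equation}\label{step}
s_k^\beta(\xi)=o\big(h(\tau_k^{\alpha+1}(\xi))\big)\qquad\text{for every }\beta>0.
\end{equation}

Next fix $\beta,\beta'>0$ and a large integer $p=p(\beta,\beta')$, and let $k\ge p$. On each $Q\in\D_{k+p}^\nu$ put $x_k^\nu=\inf_Qs_k^{\beta'}$. Let $\bar x_k^\nu$ be the conditional expectation of $x_k^\nu$ with respect to $\D_{k-p}^\nu$. We claim that, for a suitable $\beta''$,
\begin{equation}\label{sandwich}
s_k^\beta(\xi)\lesssim\max_\nu\bar x_k^\nu(\xi)\le s_k^{\beta''}(\xi).
\end{equation}
The second inequality holds because the cubes of $\D^\nu_{k-p}$ have diameter $\lesssim2^{-k}$. For the first, choose $\nu$ and $I\in\D^\nu_{k-p}$ containing $\Delta(\xi,2^{p-k})$. If $X\in\Gamma_\beta(\xi)\cap\Omega_k$, then a boundary point nearest to $X$ lies in some $Q\in\D^\nu_{k+p}$ with $Q\subset I$, and $X\in\Gamma_{\beta'}(\eta)$ for all $\eta\in Q$. Thus $s_k^\beta(\xi)\le\sum_{Q\subset I}\inf_Qs_k^{\beta'}$, and \eqref{reg} gives the claim.

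By \eqref{reg}, \eqref{step} and \eqref{sandwich}, Lemma \ref{ratio} applies to $x_k^\nu$ along each residue class of $k$ modulo $2p$. Since $x_k^\nu\le s_k^{\beta'}$, we obtain almost everywhere on $\K$
\[
\tau_m^\beta\le C\tau_m^{\beta'}+o(\tau_m^{\alpha+1}).
\]
The choice $(\beta,\beta')=(\alpha+1,\alpha)$ gives $\tau_m^{\alpha+1}\lesssim\tau_m$ for large $m$. The choices $(\beta,\alpha)$ and $(\alpha,\beta)$, together with \eqref{step}, then prove the lemma. By monotonicity, countably many $\beta$ suffice.
\end{proof}

For $R\ge R_1$ put
\[
w_k^R(\xi)=\osc_{U_k^R(\xi)}u+e_k^R(u;\xi),\qquad w_k=w_k^{R_1}.
\]
By \eqref{Poinc} and Lemma \ref{aperture}, almost everywhere on $\K$,
\begin{equation}\label{w}
(w_k^R)^2=o(h(\tau_k)),\qquad\sum_{k\le m}(w_k^R)^2=O(\tau_m).
\end{equation}
Call a family of atoms \emph{negligible} if $a_k^*\le C\max_{k-N\le l\le k}(w_l^R)^2$ for some constants $C,N,R$. For such a family, \eqref{w} gives $\Sigma_m=o(\tau_m^2/\ell(\tau_m))$. So by \eqref{upper},
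\begin{equation}\label{negl}
\sum_{k<m}a_k=o(\tau_m)\qquad\text{almost everywhere on }\K.
\end{equation}

Define the discrete clock
\[
V_m(\xi)=2\sum_{0\le k<m}\int_\Omega\kappa(X,\xi)\,\zeta_k\,G\,A\nabla u\cdot\nabla u\,dX.
\]

\begin{lemma}\label{clocks}
Almost everywhere on $\K$ we have $V_m\approx\tau_m$ for large $m$, and $V(\xi,t)=V_m(\xi)+o(\tau_m)$ uniformly for $2^{-m-1}\le t\le2^{-m}$.
\end{lemma}

\begin{proof}
We have $\mathbf 1_{\Gamma_1(\xi)}\lesssim\delta^{n-1}G\kappa(\cdot,\xi)\lesssim\mathbf 1_{\Gamma_2(\xi)}$ where $\delta\le8$, so the first assertion follows from Lemma \ref{aperture}. By the same lemma, replacing $\mathbf 1_{\{t<\delta\le1\}}$ in \eqref{clock} by $\sum_{k<m}\zeta_k=\chi_0-\chi_m$ changes $V(\xi,t)$ by $o(\tau_m)$. The remaining difference is the sum over $k<m$ and $j$ of
\[
2\int_\Omega\big(\kappa_\Psi(X,\xi)-\kappa(X,\xi)\big)\,\theta_{k-3,j}\,\zeta_k\,G\,A\nabla u\cdot\nabla u\,dX.
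\]
Both kernels have $\omega$-integral $1$ and vanish unless $|X-\xi|\lesssim\delta(X)$. After multiplication by $G$, both are bounded by $C\delta^{1-n}$ and are Lipschitz in $\xi$ with constant $C\delta^{-n}$. These functions of $\xi$ therefore form a negligible family of atoms, and \eqref{negl} applies.
\end{proof}

\subsection{Approximation by one martingale}
The splitting into several martingales in Lemma \ref{atoms} gives only upper bounds. We now construct a single martingale, as was done for harmonic functions in \cite{BKM1,Ma,Ll}. Fix one dyadic system $(\D_k)_{k\ge0}$, with $\sigma$-algebras $\F_k$ and conditional expectations $\E_k$.

\begin{lemma}\label{mart}
There are an $(\F_k)$-martingale $M_k$ and $\F_k$-measurable functions $\rho_k\ge0$ such that $|M_{k+1}-M_k|+\rho_{k+1}\lesssim\rho_k$ everywhere, and such that for almost every $\xi\in\K$:
\begin{enumerate}
\item $|\Lambda_ku-M_k-b(\xi)|\lesssim\rho_k$ for some number $b(\xi)$ and all large $k$;
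\item $\rho_k^2=o(h(\tau_k))$ and $\sum_{k\le m}\rho_k^2=O(\tau_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{w} and Egorov's theorem, there are numbers $1\ge\varepsilon_k\downarrow0$ such that, at almost every point of $\K$,
\begin{equation}\label{regular}
e_k(u;\cdot)^2+s_k^\alpha\le\varepsilon_kh(\tau_k)
\end{equation}
for all large $k$. Call $\eta\in\pO$ \emph{$l$-regular} if \eqref{regular} holds at $\eta$ for $l/2\le k\le l$ and $\tau_l(\eta)\le2^{\gamma l/4}$. Since $\tau_{k+1}/\tau_k\to1$ on $\K$, almost every point of $\K$ is $l$-regular for all large $l$.

Retain the atom $a_{l,j}[u]$ if $\Delta_{l,j}=\Delta(z_{l,j},50\cdot2^{-l})$ contains an $l$-regular point. Let $H_l$ be the sum of the retained atoms of level $l$. By \eqref{ito}, at almost every point of $\K$ the difference $\Lambda_ku-\sum_{l<k}H_l$ is eventually independent of $k$.

On $Q\in\D_l$, let $d_l$ be the largest norm $\|a_{l,j}[u]\|_l$ of a retained atom with $\Delta_{l,j}\cap Q\ne\emptyset$. By Proposition \ref{Ito}(1), $|H_l|\lesssim d_l\lesssim w_l$. Moreover, if $d_l(\xi)>0$, there is an $l$-regular $\eta$ with $|\eta-\xi|\lesssim2^{-l}$ and
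\begin{equation}\label{dl}
d_l(\xi)^2\lesssim\varepsilon_lh(\tau_l(\eta))\le2^{\gamma l/4}.
\end{equation}

For $l<k$ we have $|H_l-\E_kH_l|\lesssim2^{(l-k)/2}d_l$. Let $l\ge k$ and $Q\in\D_k$. An atom of level $l$ contributes to $\int_QH_l\,d\omega$ only if $\Delta_{l,j}$ meets both $Q$ and its complement. So \eqref{thin} and the Cauchy--Schwarz inequality give
\[
|\E_kH_l|\lesssim2^{-\gamma(l-k)}(\E_kd_l^2)^{1/2}.
\]
By \eqref{dl}, the series $M_k=\sum_{l\ge0}\E_kH_l$ converges uniformly, and it defines a martingale. Put
\[
y_k=\sum_{l\ge k}2^{-\gamma(l-k)}\E_kd_l^2,\qquad\rho_k^2=y_k+\sum_{l<k}2^{-\gamma(k-l)}d_l^2.
\]
The last two estimates give $|M_k-\sum_{l<k}H_l|\lesssim\rho_k$, which proves (1). Observe that
\begin{equation}\label{rec}
y_k=d_k^2+2^{-\gamma}\E_ky_{k+1}.
\end{equation}
With \eqref{reg} this gives $y_{k+1}\lesssim y_k$. Hence $\rho_{k+1}\lesssim\rho_k$, and then $|M_{k+1}-M_k|\lesssim\rho_k$.

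To prove (2), let $k$ be large and $\xi\in Q\in\D_k$. For $l\ge k$, each point $\eta$ which \eqref{dl} associates with a point of $Q$ satisfies $|\eta-\xi|\le2^{p-k}$, with $p$ a dimensional constant. If $l\le2(k-p)$, then $l$-regularity and \eqref{near} give
\[
\tau_l(\eta)\le(1+\varepsilon_{k-p})^{l-k+p}\,\tau_{k-p}(\eta)\lesssim2^{\gamma(l-k)/2}\,\tau_k^{\alpha+1}(\xi).
\]
If $l>2(k-p)$, then \eqref{dl} gives $2^{-\gamma(l-k)}d_l^2\lesssim2^{-\gamma l/4}$. Summing in $l$, we find
\[
y_k(\xi)\lesssim\varepsilon_kh(\tau_k^{\alpha+1}(\xi))+1.
\]
So $y_k=o(h(\tau_k))$ almost everywhere on $\K$, by Lemma \ref{aperture}.

Now apply Lemma \ref{ratio} to $x_k=y_{k+1}$, for which $\bar x_k\le2^\gamma y_k$. Put $Y_m=\sum_{k\le m}y_k$. Summing \eqref{rec} and using \eqref{w}, we get
\[
Y_m\le O(\tau_m)+2^{-\gamma}(Y_m+y_{m+1})+o(\tau_m+Y_m).
\]
Hence $Y_m=O(\tau_m)$. The other part of $\rho_k^2$ is controlled by $d_l\lesssim w_l$ and \eqref{w}.
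\end{proof}

\subsection{Identification of the clock}
Put $\langle M\rangle_m=\sum_{k<m}\E_k(M_{k+1}-M_k)^2$. We compare this with $V_m$ over long blocks of scales. Ivrii \cite{Iv} uses a block comparison of this kind for Bloch functions in the disc.

\begin{lemma}\label{bracket}
Almost everywhere on $\K$ we have $\langle M\rangle_m/V_m\to1$.
\end{lemma}

\begin{proof}
Fix an integer $N\ge1$, and put
\[
Z_k=\Lambda_{k+N}u-\Lambda_ku,\qquad J_m=\Big(\sum_{k<m}Z_k^2\Big)^{1/2}.
\]
We shall show that, for almost every $\xi\in\K$,
\begin{equation}\label{two}
\limsup_{m\to\infty}\frac{|J_m-\sqrt{N\langle M\rangle_m}|}{\sqrt{\tau_m}}\le C(\xi),\qquad
\limsup_{m\to\infty}\frac{|J_m-\sqrt{NV_m}|}{\sqrt{\tau_m}}\le C(\xi),
\end{equation}
with $C(\xi)$ independent of $N$. Since $V_m\approx\tau_m$, the lemma then follows by dividing by $\sqrt N$ and letting $N\to\infty$.

\emph{The first estimate.} The functions $(M_{k+N}-M_k)^2$ and $\langle M\rangle_{k+N}-\langle M\rangle_k$ are $\F_{k+N}$-measurable. They have the same conditional expectation given $\F_k$, and it is at most $C_N\rho_k^2$. Apply Lemma \ref{ratio} to both, along the residue classes modulo $N$. By Lemma \ref{mart}(2),
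\[
\sum_{k<m}(M_{k+N}-M_k)^2=\sum_{k<m}\big(\langle M\rangle_{k+N}-\langle M\rangle_k\big)+o(\tau_m)=N\langle M\rangle_m+o(\tau_m).
\]
For large $k$, Lemma \ref{mart}(1) gives $|Z_k-(M_{k+N}-M_k)|\lesssim\rho_k+\rho_{k+N}$. Minkowski's inequality, Lemma \ref{mart}(2) and $\tau_{m+N}/\tau_m\to1$ now give the first estimate in \eqref{two}.

\emph{The second estimate.} Implicit constants in this step do not depend on $N$. Let $v^{k,i}=(u-u(X_{k,i}))^2$, so that $\dv A\nabla v^{k,i}=2A\nabla u\cdot\nabla u$. Sum \eqref{ito} over $N$ consecutive levels, multiply by $\theta_{k,i}(\xi)$, and sum in $i$:
\begin{equation}\label{block}
\sum_i\theta_{k,i}\,\big(\Lambda_{k+N}v^{k,i}-\Lambda_kv^{k,i}\big)
=V_{k+N}-V_k+\sum_{l=k}^{k+N-1}\sum_{i,j}\theta_{k,i}\,a_{l,j}[v^{k,i}].
\end{equation}
If $|\xi-\xi_{k,i}|\le(200C_n+3)2^{-k}$, then $X_{k,i}\in U_k(\xi)$. Consecutive regions $U_q(\xi)$ intersect, so $|u-u(X_{k,i})|\le\sum_{q=k}^lw_q(\xi)$ on $U_l(\xi)$. For these $i$, therefore,
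\begin{equation}\label{ev}
e_l(v^{k,i};\xi)\le2w_l(\xi)\sum_{q=k}^lw_q(\xi),\qquad l\ge k.
\end{equation}

Consider the left side of \eqref{block}, and put $\tilde w_k=w_k+w_{k+N}$. Let $\theta_{k,i}(\xi)\ne0$. By Proposition \ref{Ito}(2), we have $|\Lambda_kv^{k,i}|\lesssim w_k^2$, and $|u-u(X_{k,i})-Z_k|\lesssim\tilde w_k$ on $U_{k+N}(\xi)$. Applying Proposition \ref{Ito}(2) to $v^{k,i}$ at level $k+N$, we see that the left side of \eqref{block} differs from $Z_k^2$ by at most $C\tilde w_k(|Z_k|+\tilde w_k)$.

On the right side, replace $\theta_{k,i}(\xi)$ by the constant $\theta_{k,i}(z_{l,j})$. This produces the atoms
\[
a^{(k)}_{l,j}=\sum_i\theta_{k,i}(z_{l,j})\,a_{l,j}[v^{k,i}].
\]
By Proposition \ref{Ito}(1) and \eqref{ev}, for each fixed value of $l-k$ they form a negligible family. Since $|\nabla\theta_{k,i}|\lesssim2^k$, the error of the replacement is at most
\[
C\sum_{l=k}^{k+N-1}2^{k-l}w_l\sum_{q=k}^lw_q\lesssim\sum_{q=k}^{k+N-1}2^{(k-q)/2}w_q^2.
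\]

Now sum \eqref{block} over $k<m$. We use \eqref{w}, \eqref{negl}, the Cauchy--Schwarz inequality, and $\sum_{k<m}(V_{k+N}-V_k)=NV_m+o(\tau_m)$. For all $m$ beyond a threshold depending on $N$ and $\xi$, we obtain
\[
|J_m^2-NV_m|\le C(\xi)\big(J_m\sqrt{\tau_m}+\tau_m\big).
\]
For non-negative numbers, $|x^2-y^2|\le ax+a^2$ implies $|x-y|\le2a$. This gives the second estimate in \eqref{two}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We embed $M_k$ in Brownian motion by Strassen's method \cite{St}. Recall Skorokhod's theorem: a centred law supported in $[-b,b]$ is the law of Brownian motion at its exit time from an independent random subinterval of $[-b,b]$, and the mean of this time is the variance of the law.

Choose $Q_0\in\D_0$ with probabilities proportional to $\omega$, independently of a Brownian motion $W$, and put $T_0=0$. Suppose that $Q_k\in\D_k$ and $T_k$ have been chosen. Embed the conditional law of $M_{k+1}-M_k$ on $Q_k$ in $W(T_k+\cdot)-W(T_k)$; this defines $T_{k+1}$. Then use fresh randomness to choose a child $Q_{k+1}$ of $Q_k$, according to $\omega$ conditioned on the value of $M_{k+1}-M_k$ just obtained.

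The sequence $(Q_k)$ has the law of the chain of cubes containing a point of law $\omega/\omega(\pO)$. It therefore determines such a point $\xi$, and
\[
M_k(\xi)-M_0(\xi)=W(T_k).
\]
Let $\G_k$ be the history of the construction up to step $k$, and let $b_k=\max_{Q_k}|M_{k+1}-M_k|$. Then
\begin{equation}\label{mod}
|W(s)-W(T_k)|\le b_k\lesssim\rho_k(\xi),\qquad T_k\le s\le T_{k+1}.
\end{equation}
For $x_k=T_{k+1}-T_k$ we have $\bar x_k=\E_k(M_{k+1}-M_k)^2\approx b_k^2$, by \eqref{reg}. Comparison with the exit time from $[-b_k,b_k]$ gives $\E[\exp(x_k/(2b_k^2))|\G_k]\le1/\cos1<2$ on $\{b_k>0\}$. By Lemmas \ref{ratio}, \ref{mart} and \ref{bracket}, almost surely on $\{\xi\in\K\}$,
\[
T_m=\langle M\rangle_m+o(\tau_m)=V_m+o(\tau_m).
\]

Put $T(2^{-k})=T_k$, interpolate linearly, and let $T=0$ on $[1,\infty)$. Assertion (1) follows from Lemma \ref{clocks}. If $X\in\Gamma_\beta(\xi)\cap\Omega_k$, then $X\in U_k^R(\xi)$ with $R=R_1+1+\beta$. By Proposition \ref{Ito}(2), Lemma \ref{mart}, \eqref{mod} and \eqref{w},
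\[
\big|u(X)-W(T(\delta(X)))\big|\le C(w_k^R+\rho_k)+O(1)=o\big(\sqrt{h(\tau_k)}\big).
\]
This is assertion (2). \qed

\section{Proof of Theorem \ref{T3}}\label{S5}

\subsection{General operators}
We use the laws of Khinchin and Chung for Brownian motion: almost surely,
\begin{equation}\label{BM}
\limsup_{s\to\infty}\frac{W(s)}{\sqrt{2s\log\log s}}=1,\qquad
\liminf_{s\to\infty}\sqrt{\frac{\log\log s}{s}}\,\max_{[0,s]}|W|=\frac\pi{\sqrt8}.
\end{equation}
Work on the event $\{\xi\in\K\}$ in Theorem \ref{T2}. The function $T$ is continuous and tends to $\infty$ as $t\to0$, so it takes every non-negative value.

For each small $t$, the cone $\Gamma_\beta(\xi)$ contains a corkscrew point $X$ with $2t\le\delta(X)\le2t/c_0$. On $[t,2t/c_0]$, the oscillation of $W\circ T$ is $o(\sqrt{h(T(t))})$ by \eqref{mod}, and that of $T$ is $o(T(t))$. Hence
\[
u(X)=W(T(t))+o\big(\sqrt{h(T(t))}\big).
\]
Conversely, Theorem \ref{T2}(2) approximates every value of $u$ in the cone near $\xi$ by a value of $W\circ T$. So the upper limit in \eqref{LIL} equals the first limit in \eqref{BM}. In the same way,
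\[
N_\beta u(\xi;t)=\max_{[0,T(t)]}|W|+o\big(\sqrt{h(T(t))}\big),
\]
and \eqref{Chung} follows from the second limit in \eqref{BM}. Both conclusions concern $\xi$ alone, so they hold for $\omega$-almost every $\xi\in\K$.

\subsection{The Laplacian in a Lipschitz domain}
We use the following classical facts \cite{Da,Ke}. Harmonic measure and surface measure $\sigma$ are mutually absolutely continuous. Write $d\omega=P\,d\sigma$. At almost every $\xi$, the boundary has a tangent plane, $0<P(\xi)<\infty$, and $\nabla G$ converges non-tangentially to $P(\xi)$ times the inner unit normal.

At such a point every cone $\Gamma_\beta(\xi)$ contains an initial segment of the normal. The preceding argument therefore works for all $\beta>0$.

Integrating $\nabla G$ along the segment from $\xi$ to $X$ shows that $G(X)/\delta(X)\to P(\xi)$ as $X\to\xi$ in any cone. For almost every $\xi$, the rescaled measures $r^{-n}\omega(\xi+r\,\cdot)$ converge weakly to $P(\xi)$ times Lebesgue measure on the tangent plane. Hence, in any cone,
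\[
\delta(X)^{-n}\int\Psi\Big(\frac{|X-\eta|}{\delta(X)}\Big)d\omega(\eta)\to P(\xi)\,m(\Psi),\qquad
m(\Psi):=\int_{\R^n}\Psi\big(\sqrt{1+|z|^2}\big)\,dz.
\]
Since $V(\xi,t)\to\infty$, it follows that almost everywhere on $\K$,
\[
V(\xi,t)=\frac{2+o(1)}{m(\Psi)}\int_{\{t<\delta\le r_0\}}\Psi\Big(\frac{|X-\xi|}{\delta(X)}\Big)|\nabla u|^2\delta^{1-n}\,dX.
\]
By Lemma \ref{clocks}, the clocks belonging to two choices of $\Psi$ have ratio tending to $1$ almost everywhere on $\K$. So, for admissible $\Psi^-\le\mathbf 1_{[1,1+\alpha)}\le\Psi^+$,
\[
m(\Psi^-)\le\liminf_{t\to0}\frac{2S_\alpha u(\xi;t)^2}{V(\xi,t)}\le\limsup_{t\to0}\frac{2S_\alpha u(\xi;t)^2}{V(\xi,t)}\le m(\Psi^+).
\]
Letting $m(\Psi^\pm)\to m_\alpha$ along a sequence completes the proof. \qed

\section{Remarks on the apertures in the upper half-space}

In a general uniform domain we have proved Theorem \ref{T1} only for large $\beta$. However, the required $\beta$ does not depend on $L$, and in the half-space this removes the restriction.

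\begin{theorem}\label{T4}
Let $\Omega=\R^n\times(0,\infty)$ and $0<\alpha<\beta$. Then the conclusion of Theorem \ref{T1} holds with $S_\beta u(\xi;t/\beta,\beta r)$ replaced by $S_\beta u(\xi;t/b,br)$, where $b\ge2$ depends only on $n$. The constants $C,c$ now depend on $\beta$ as well.
\end{theorem}

\begin{proof}
Let $b\ge2$ be an aperture given by Theorem \ref{T1} for the half-space and $\alpha=1$. For small $\varepsilon=\varepsilon(n,\beta)$, the map $(x,y)\mapsto(x,\varepsilon y)$ takes $\Gamma_\beta(\xi)$ onto a cone containing $\Gamma_b(\xi)$. It takes $L$ to another real uniformly elliptic operator and preserves elliptic measure. It changes the area integral over a given region by at most a constant factor.

Cover $\Delta$ by boundedly many surface balls of radius $\varepsilon r$, and apply Theorem \ref{T1} to the new operator on each of them. This gives the required estimate for the oscillation of $u$ on the segment $\{\xi\}\times(t,r]$. Finally, for $(x,y)\in\Gamma_\alpha(\xi)$, cover the segment from $(x,y)$ to $(\xi,y)$ by boundedly many balls of radius $cy$ whose doubles lie in $\Gamma_\beta(\xi;y/2,2y)$. The inequalities of Moser and Poincar\'e give
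\[
|u(x,y)-u(\xi,y)|\lesssim S_\beta u(\xi;y/2,2y),
\]
which completes the proof.
\end{proof}

In particular, in the half-space the Chang--Wilson--Wolff theorem holds with respect to elliptic measure for every real elliptic operator and for an area function of any aperture.

\begin{thebibliography}{99}

\bibitem{AHMT1} M. Akman, S. Hofmann, J.M. Martell and T. Toro, Square function and non-tangential maximal function estimates for elliptic operators in 1-sided NTA domains satisfying the capacity density condition, \emph{Adv. Calc. Var.} 16 (2023); arXiv:2103.10046.

\bibitem{AHMT2} M. Akman, S. Hofmann, J.M. Martell and T. Toro, Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition, \emph{Forum Math.} 35 (2023); arXiv:1901.08261.

\bibitem{BKM1} R. Ba\~nuelos, I. Kleme\v s and C.N. Moore, An analogue for harmonic functions of Kolmogorov's law of the iterated logarithm, \emph{Duke Math. J.} 57 (1988), 37--68.

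\bibitem{BKM2} R. Ba\~nuelos, I. Kleme\v s and C.N. Moore, The lower bound in the law of the iterated logarithm for harmonic functions, \emph{Duke Math. J.} 60 (1990), 689--715.

\bibitem{BM1} R. Ba\~nuelos and C.N. Moore, Sharp estimates for the nontangential maximal function and the Lusin area function in Lipschitz domains, \emph{Trans. Amer. Math. Soc.} 312 (1989), 641--662.

\bibitem{BM2} R. Ba\~nuelos and C.N. Moore, \emph{Probabilistic Behavior of Harmonic Functions}, Progress in Mathematics 175, Birkh\"auser, 1999.

\bibitem{BG} D.L. Burkholder and R.F. Gundy, Distribution function inequalities for the area integral, \emph{Studia Math.} 44 (1972), 527--544.

\bibitem{CFK} L. Caffarelli, E. Fabes and C. Kenig, Completely singular elliptic-harmonic measures, \emph{Indiana Univ. Math. J.} 30 (1981), 917--924.

\bibitem{CWW} S.-Y.A. Chang, J.M. Wilson and T.H. Wolff, Some weighted norm inequalities concerning the Schr\"odinger operators, \emph{Comment. Math. Helv.} 60 (1985), 217--246.

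\bibitem{Da} B.E.J. Dahlberg, Estimates of harmonic measure, \emph{Arch. Rational Mech. Anal.} 65 (1977), 275--288.

\bibitem{DJK} B.E.J. Dahlberg, D.S. Jerison and C.E. Kenig, Area integral estimates for elliptic differential operators with non-smooth coefficients, \emph{Ark. Mat.} 22 (1984), 97--108.

\bibitem{FS} C. Fefferman and E.M. Stein, $H^p$ spaces of several variables, \emph{Acta Math.} 129 (1972), 137--193.

\bibitem{Fr} D. Freedman, Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product, \emph{Ann. Probab.} 1 (1973), 910--925.

\bibitem{GKLN} M.J. Gonz\'alez, P. Koskela, J.G. Llorente and A. Nicolau, Distributional inequalities for non-harmonic functions, \emph{Indiana Univ. Math. J.} 52 (2003), 191--226.

\bibitem{HK} T. Hyt\"onen and A. Kairema, Systems of dyadic cubes in a doubling metric space, \emph{Colloq. Math.} 126 (2012), 1--33.

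\bibitem{Iv} O. Ivrii, On Makarov's principle in conformal mapping, arXiv:1604.05619.

\bibitem{Ke} C.E. Kenig, \emph{Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems}, CBMS Regional Conference Series 83, Amer. Math. Soc., 1994.

\bibitem{KKPT} C. Kenig, H. Koch, J. Pipher and T. Toro, A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations, \emph{Adv. Math.} 153 (2000), 231--298.

\bibitem{LPW} J. Li, J. Pipher and L. Wu, Chernoff--Hoeffding inequalities, almost orthogonality and bounded multi-parameter square functions, arXiv:2611.39239.

\bibitem{Ll} J.G. Llorente, Boundary values of harmonic Bloch functions in Lipschitz domains: a martingale approach, \emph{Potential Anal.} 9 (1998), 229--260.

\bibitem{LN} J.G. Llorente and A. Nicolau, The law of the iterated logarithm for smooth functions, arXiv:2605.20018.

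\bibitem{Ma} N.G. Makarov, Probability methods in the theory of conformal mappings, \emph{Leningrad Math. J.} 1 (1990), 1--56.

\bibitem{MU} T. Murai and A. Uchiyama, Good $\lambda$ inequalities for the area integral and the nontangential maximal function, \emph{Studia Math.} 83 (1986), 251--262.

\bibitem{St} V. Strassen, Almost sure behavior of sums of independent random variables and martingales, \emph{Proc. Fifth Berkeley Sympos. Math. Statist. Probab.}, Vol. II, Part 1, 1967, 315--343.

\bibitem{Sw} C. Sweezy, $L$-harmonic functions and the exponential square class, \emph{Pacific J. Math.} 147 (1991), 187--200.

\end{thebibliography}
\end{document}
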